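# Index congruences for finite group actions: Haution's question and the Monster manifold problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite $p$-group acting faithfully on a closed connected almost complex manifold of complex dimension $n$, with some Chern number prime to $p$, embeds in $GL_n(\mathbb C)$. This answers a question of Haution. A related divisibility theorem shows that no closed spin 24-manifold, connected or not, realizes monstrous moonshine as its equivariant Witten genus, for any choice of constant terms. We also deduce that a closed connected manifold with a nonzero Pontryagin number has Jordan diffeomorphism group.

## 1. Results

Manifolds are smooth and closed, actions are smooth, and representations are complex. A *$G$-bundle* is a complex $G$-vector bundle. Characteristic classes are nonequivariant unless stated otherwise. We write $\hat A(X,E)=\int_X\hat A(X)\operatorname{ch}E$, and $v_p$ for the $p$-adic valuation.

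### 1.1. Haution's question

Haution [H] proved that a finite $p$-group acting on a smooth connected complex projective variety of dimension $n$, with a Chern number prime to $p$, acts through a subgroup of $GL_n(\mathbb C)$. His proof uses essential dimension. He asked whether the resulting fixed-point theorem holds in differential topology:

> Let a finite $p$-group $G$ act on an almost complex manifold $X$ of complex dimension $n$, preserving the structure, and suppose some Chern number of $X$ is prime to $p$. Is $X^G$ nonempty when $n$ is smaller than the least dimension of a nonabelian representation of $G$?

Outside the algebraic setting, this was known for abelian $G$ (tom Dieck [tD]) and for $p$ odd with $n<p$ (Gettig [G]). We prove it in general, together with the embedding theorem and an oriented version. Consider two hypotheses on a $G$-manifold $X$.

- **(U)** $G$ preserves an almost complex structure, and some Chern number of $X$ is prime to $p$.
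- **(O)** $p$ is odd, $G$ preserves an orientation, and some Pontryagin number of $X$ is prime to $p$.

**Theorem A.** *Let a finite $p$-group $G$ act faithfully on a connected manifold $X$ of real dimension $2n$. If (U) or (O) holds, then $G$ embeds in $GL_n(\mathbb C)$.*

**Corollary B.** *Let a finite $p$-group $G$ act on a $2n$-manifold $X$ satisfying (U) or (O). If every $n$-dimensional representation of $G$ has abelian image, then $X^G\neq\varnothing$. In particular, Haution's question has an affirmative answer.*

### 1.2. The Monster manifold problem

Let $X$ be a spin 24-manifold with Dirac operator $D$. For a finite-order symmetry $g$ lifted to the spin structure, put
$$\mathcal Z_g(X;\tau)=q^{-1}\operatorname{tr}\Big(g\ \Big|\ \operatorname{Ind}\big(D\otimes\textstyle\bigotimes_{k\ge1}S_{q^k}T_{\mathbb C}X\big)\Big),\qquad q=e^{2\pi i\tau}.$$
This is the equivariant Witten genus divided by $\Delta$. If $X$ is string, then
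$$\mathcal Z_1=\hat A(X)(j-744)+\hat A(X,T_{\mathbb C}X).$$

Hirzebruch [HBJ, pp. 86–87] asked for such a manifold with $\mathcal Z_1=j-744$ and an action of the Monster $\mathbb M$, as a geometric source of moonshine. Mahowald and Hopkins [MH] constructed the manifold without the action.

Gettig [G] recently proved that a nontrivial action on a connected $X$ forces $\hat A(X,T_{\mathbb C}X)\equiv24\hat A(X)\pmod{13}$. This excludes Hirzebruch's normalization. However, the constant term is immaterial to moonshine, and the congruence allows, for example, $j-720$. It also does not cover disconnected manifolds. The next theorem closes both possibilities.

Let $z\in\mathbb M$ have class 3B. Its McKay–Thompson series is $T_{3B}=(\eta(\tau)/\eta(3\tau))^{12}+12$ [CN].

**Theorem C.**

1. *If $\mathbb M$ acts nontrivially on a connected oriented $2m$-manifold $X$, then $v_3(\hat A(X,E))\ge 7-\lfloor m/2\rfloor$ for every $\mathbb M$-bundle $E$. In particular, if $X$ is spin of dimension 24, then $\hat A(X)$ and the whole Witten genus are divisible by 3.*
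2. *Let $X$ be any spin 24-manifold, possibly disconnected, with an $\mathbb M$-action lifted to the spin structure. If $\mathcal Z_z(X)=aT_{3B}+b$ with $a\in\mathbb Z$ and $b\in\mathbb C$, then $3\mid a$.*

This rests on a general divisibility theorem.

**Theorem D.** *Let $p$ be an odd prime and $z$ a central element of order $p$ in a finite group $G$. Suppose that $p^r$ divides the degree of every irreducible representation of $G$ that is nontrivial on $z$. Let $G$ act on an oriented $2m$-manifold $X$, preserving orientation, so that $X^z$ contains no component of $X$. Then, for every $G$-bundle $E$,*
$$v_p(\hat A(X,E))\ \ge\ r-\lfloor m/(p-1)\rfloor .$$

### 1.3. The Jordan property

A group is *Jordan* if its finite subgroups have abelian subgroups of uniformly bounded index. Ghys asked whether $\operatorname{Diff}(X)$ is always Jordan. This fails for $T^2\times S^2$. It holds for connected $X$ with $\chi(X)\ne0$ and for several other classes (see the survey [M]), and for connected 4-manifolds of nonzero signature [MSC]. We extend the last result to all dimensions and all Pontryagin numbers.

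**Theorem E.** *If a connected oriented manifold $X$ has a nonzero Pontryagin number, then $\operatorname{Diff}(X)$ is Jordan.*

### 1.4. Method and credit

Chen and Han [CH] obtain mod 3 congruences in dimension 24 by comparing an integral generating series of twisted indices with its transform under $\tau\mapsto-1/\tau$. They pass between twisted signatures and Dirac indices, powers of 2 being harmless.

Two of our proofs also compare a series of indices with a transform, but equivariantly, so that the coefficients are divisible by character degrees. The substitution is $s\mapsto\zeta s$ for Theorem A and $\tau\mapsto-1/\tau$ for Theorem C(2).

The minimal basis of central characters in §3 comes from Karpenko and Merkurjev [KM]. Lemma 1 plays the role of their $K$-theory computation for Severi–Brauer varieties. The use of denominators in §4 parallels the algebraic argument of Kollár and Zhuang [KZ].

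## 2. Twisted indices

Let a finite group $G$ act on a $2m$-manifold $Y$, and let $E\in K_G(Y)$.

If $G$ preserves an almost complex structure, the twisted spin$^c$ Dirac operator has index $\int_Y\operatorname{Td}(Y)\operatorname{ch}E$. If $G$ preserves an orientation, the twisted signature operator has index
$$\operatorname{Sig}(Y,E)=\int_Y\hat L(Y)\operatorname{ch}E,\qquad \hat L=\prod_{i=1}^m\frac{x_i}{\tanh(x_i/2)}=2^m+\cdots .$$
Each index is the dimension of a virtual representation of $G$ [AS]. We use two standard facts.

**(F1)** Suppose a central subgroup $C$ acts trivially on $Y$. Then every $G$-bundle is a sum of $G$-subbundles on which $C$ acts through a single character, called the *weight*. If $E$ has weight $\chi$, then $C$ acts through $\chi$ on either index representation.

**(F2)** Let $\beta$ be a monomial in the Chern classes of $G$-bundles $E_i$. Then some $B\in K_G(Y)$ has $\operatorname{ch}B=\beta+{}$terms of higher degree. If the $E_i$ have trivial weight, so does $B$.

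For (F2), note that $\gamma^k(E-\operatorname{rk}E)$ is an integral combination of exterior powers of $E$. Its Chern character is the $k$-th elementary symmetric function of the $e^{x_i}-1$, which is $c_k(E)+\cdots$.

Throughout, $\zeta=e^{2\pi i/p}$.

## 3. Proofs of Theorem A and Corollary B

**Lemma 1.** *Let $Q$ be an integer-valued polynomial of degree $k$ with leading coefficient $a/k!$, where $p\nmid a$. If $p^r\mid Q(j)$ for all $j\geq0$ prime to $p$, then $p^r\mid k+1$.*

*Proof.* Write
$$\Phi(s)=\sum_{j\ge0}Q(j)s^j=\frac{A(s)}{(1-s)^{k+1}},\qquad A\in\mathbb Z[s],\quad A(1)=a.$$
Let $R=\mathbb Z_{(p)}[\zeta]/(p^r(1-\zeta))$. The hypothesis gives $\Phi(\zeta s)=\Phi(s)$ in $R[[s]]$. Hence
$$A(s)(1-\zeta s)^{k+1}=A(\zeta s)(1-s)^{k+1}\quad\text{in }R[s].$$

Since $A(1)$ is a unit, $A(s)$ is invertible modulo $(s-1)^{k+1}$. Thus $(s-1)^{k+1}$ divides $(s-\zeta^{-1})^{k+1}$ in $R[s]$. Both polynomials are monic of the same degree, so they are equal.

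Comparing coefficients of $s^k$ gives $(k+1)(1-\zeta^{-1})=0$ in $R$. So $p^r$ divides $k+1$ in $\mathbb Z_{(p)}[\zeta]$, and therefore in $\mathbb Z$. ∎

For the rest of this section, $G$ is a finite $p$-group. Call a connected even-dimensional $G$-manifold $M$ *good* if both of the following hold:

- $M$ has an invariant almost complex structure (case U), or $p$ is odd and $M$ has an invariant orientation (case O);
- some monomial in the Chern classes of $G$-bundles has integral over $M$ prime to $p$.

The action need not be faithful. The manifolds of Theorem A are good, since Pontryagin classes are, up to sign, Chern classes of $T_{\mathbb C}X$.

**Lemma 2.** *If $M$ is good and $C\le G$ is central and elementary abelian, then some $G$-invariant component of $M^C$ is good.*

*Proof.* By iteration, we may assume that $C=\langle z\rangle$ has order $p$.

The normal bundle $N$ of $M^z$ has a $G$-invariant complex structure. In case U it is inherited from $M$, and $M^z$ is almost complex. In case O, take the structure for which $z$ has eigenvalues $\zeta^a$ with $1\le a\le(p-1)/2$, and orient $M^z$ accordingly.

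Let $\alpha$ be a top-degree monomial with $p\nmid\int_M\alpha$, and let $\alpha_C$ be the same monomial in $C$-equivariant Chern classes. Let $t\in H^2(BC;\mathbb F_p)$ be the first Chern class of a faithful character. The localization formula in mod $p$ equivariant cohomology gives
$$\int_M\alpha=\sum_{F}\int_F\frac{\alpha_C|_F}{e_C(N|_F)}\quad\text{in }\mathbb F_p[t^{\pm1}],$$
where $F$ runs over the components of $M^z$.

Each summand has degree zero. It is a universal $\mathbb F_p$-combination of mixed Chern numbers of the $z$-eigenbundles of $N$ and of the bundles occurring in $\alpha$.

Because $z$ is central, $F$ and $gF$ contribute equally for every $g\in G$. Nontrivial orbits of components therefore contribute zero. So some invariant $F$ contributes a nonzero term. The eigenbundles over this $F$ are $G$-bundles, so $F$ is good. ∎

*Proof of Theorem A.* Let $C\cong(\mathbb Z/p)^\rho$ be the group of central elements of $G$ of order dividing $p$, and let $C^\vee$ be its character group.

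**Step 1: a manifold with line bundles of every weight.** By Lemma 2, choose a good component $F$ of $X^C$, of dimension $2f$, with normal bundle $N$. Since $X$ is connected and the action is faithful, $C$ acts faithfully on the fibres of $N$.

Consequently, the weights of $N$ in case U, or of $N\otimes\mathbb C$ in case O, contain a basis $\chi_1,\dots,\chi_\rho$ of $C^\vee$. Let $N_i$ be the corresponding weight bundles. Then
$$\sum_i\operatorname{rk}N_i\le n-f.$$
In case O this holds because the $2\rho$ characters $\chi_i^{\pm1}$ are distinct, and conjugate weights have equal multiplicity.

Put
$$Y=\mathbb P(N_1)\times_F\cdots\times_F\mathbb P(N_\rho),\qquad\text{so that}\qquad \tfrac12\dim Y\le n-\rho .\tag{1}$$
The group $C$ acts trivially on $Y$. An invariant connection gives $Y$ an invariant almost complex structure in case U, and $Y$ has an invariant orientation in case O.

Multiply the monomial on $F$ by the top fibre powers of the hyperplane classes. Its integral is unchanged, so $Y$ is good. The tautological line bundles have weights $\chi_i$. Hence every character of $C$ is the weight of a $G$-line bundle on $Y$.

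**Step 2: a minimal basis.** For $\psi\in C^\vee$, let $d(\psi)$ be the least degree of an irreducible representation of $G$ on which $C$ acts through $\psi$. Irreducible degrees are powers of $p$, so $d(\psi)$ divides the degree of every such representation.

Choose $\psi_1,\dots,\psi_\rho$ successively, with $\psi_i$ minimizing $d$ outside $\langle\psi_1,\dots,\psi_{i-1}\rangle$. Then
$$d(\psi_i)\mid d(\psi)\qquad\text{for all }\psi\notin\langle\psi_1,\dots,\psi_{i-1}\rangle.\tag{2}$$

Choose $G$-line bundles $L_i$ on $Y$ of weight $\psi_i$, and put $\ell_i=c_1(L_i)$. Every $G$-bundle on $Y$ is a sum of bundles $E\otimes\prod L_i^{e_i}$ with $E$ of trivial weight. Its Chern classes are therefore integral polynomials in the $\ell_i$ and in Chern classes of bundles of trivial weight.

Since $Y$ is good, there are a monomial $\beta$ in the latter classes and integers $k_i\ge0$ such that
$$a=\int_Y\beta\,\ell_1^{k_1}\cdots\ell_\rho^{k_\rho}\quad\text{is prime to }p.$$
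By (1), $\sum(k_i+1)\le n$.

**Step 3: the congruence.** Let $B$ be the class of trivial weight attached to $\beta$ by (F2). Let $\operatorname{ind}$ denote the spin$^c$ index in case U and the twisted signature in case O. For fixed $i$, set
$$Q_i(j)=\operatorname{ind}\Big(Y,\ B\cdot L_i^{\,j}\prod_{l\ne i}(L_l-1)^{k_l}\Big).$$
This is an integer-valued polynomial of degree $k_i$. Its leading coefficient is $ua/k_i!$, where $u=1$ in case U and $u$ is a power of 2 in case O. In both cases $p\nmid ua$.

Every weight in the twisting class has the form $\psi_i^j\prod_{l\ne i}\psi_l^{e_l}$. If $p\nmid j$, such a weight lies outside $\langle\psi_1,\dots,\psi_{i-1}\rangle$. By (F1) and (2), $d(\psi_i)\mid Q_i(j)$ for these $j$.

Lemma 1 now gives $d(\psi_i)\mid k_i+1$. Hence $\sum_i d(\psi_i)\le n$.

The sum of irreducible representations realizing the $d(\psi_i)$ is faithful on $C$. Every nontrivial normal subgroup of $G$ meets $C$ nontrivially, so this sum is faithful on $G$. ∎

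The proof used only that $X$ is good. In that generality it is sharp for every $G$: if $V$ is a faithful representation, then $\mathbb P(V\oplus\mathbb C)$ is good and the action on it is faithful.

*Proof of Corollary B.* Nontrivial orbits of components contribute multiples of $p$ to characteristic numbers. So some invariant component $X_0$ satisfies (U) or (O). By Theorem A and the hypothesis, $G$ acts on $X_0$ through an abelian quotient.

It remains to recall why an abelian $p$-group $G$ has a fixed point on a good manifold (compare [tD]). We use induction on $|G|$, the trivial group being clear.

Take $Z\le G$ of order $p$, and a good component $F$ of its fixed set. Every character of $Z$ extends to $G$. So each weight bundle on $F$ becomes a $G/Z$-bundle after twisting by a character of $G$, and this does not change its Chern classes. Thus $F$ is good for $G/Z$, and induction applies. ∎

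## 4. Proof of Theorem D

In this section, manifolds are oriented and even-dimensional, and $G$ preserves orientations. Put $Z=\langle z\rangle$. Let $\mathcal R(M)\subset H^{\rm ev}(M;\mathbb Q)$ be the ring spanned over $\mathbb Z[\frac12]$ by the Chern characters of $G$-bundles.

For a real $G$-vector bundle $\nu$ of even rank, with formal roots $\pm x_i$, put $\kappa(\nu)=\prod\cosh(x_i/2)$. With $u_i=e^{x_i}+e^{-x_i}-2$, we have
$$\cosh(x_i/2)^{\pm1}=(1+u_i/4)^{\pm1/2}\in\mathbb Z[\tfrac12][[u_i]].$$
The elementary symmetric functions of the $u_i$ are integral combinations of the $\operatorname{ch}\Lambda^k\nu_{\mathbb C}$. Therefore
$$\kappa(\nu)^{\pm1}\text{ are polynomials over }\mathbb Z[\tfrac12]\text{ in the }\operatorname{ch}\Lambda^k\nu_{\mathbb C}.\tag{3}$$

**Lemma 3.** *Suppose $Z$ acts trivially on a $G$-manifold $Y$ of dimension $2m$, and $Y$ has a $G$-line bundle $L$ of nontrivial weight. Then*
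$$v_p\Big(\int_Y\hat A(Y)\,e\Big)\ge r-\lfloor m/(p-1)\rfloor\qquad\text{for all }e\in\mathcal R(Y).$$

*Proof.* We treat each orbit of components separately. By (F1), we may take $e=\operatorname{ch}E$, with $E$ of constant rank and of a single weight.

We have $\hat A(Y)=2^{-m}\hat L(Y)\kappa(TY)^{-1}$, and $T_{\mathbb C}Y$ has trivial weight. By (3) and (F1),
$$v_p(\hat A(Y,E'))\ge r\quad\text{for every }E'\in K_G(Y)\text{ of nontrivial weight.}\tag{4}$$

It remains to treat $E$ of trivial weight. Let $\beta$ be a top-degree monomial in the Chern classes of $E$ and $T_{\mathbb C}Y$, and take $B$ as in (F2). Then
$$\int_Y\beta=\hat A(Y,B\otimes L),$$
which is divisible by $p^r$ by (4).

Finally, $v_p((k+1)!)\le k/(p-1)$. So the coefficient of $x^k$ has valuation at least $-k/(p-1)$ in $e^x$, in $\sinh(x/2)/(x/2)$, and hence in the inverse of the latter. The top-degree part of $\hat A(Y)\operatorname{ch}E$ is therefore a combination of monomials $\beta$ with coefficients in $p^{-\lfloor m/(p-1)\rfloor}\mathbb Z_{(p)}$. ∎

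The next lemma is a form of the Atiyah–Hirzebruch Riemann–Roch theorem.

**Lemma 4.** *For a smooth $G$-map $f:M'\to M$, the Gysin map satisfies*
$$f_!\big(\hat A(M')\mathcal R(M')\big)\subset\hat A(M)\mathcal R(M).$$

*Proof.* Lift $f$ to an equivariant embedding $M'\subset M\times U$, where $U$ is a unitary representation. The normal bundle $\nu$ is oriented, of even rank $2k$.

The signature symbol $[\Lambda^+\nu_{\mathbb C},\Lambda^-\nu_{\mathbb C}]\in K_G(\nu)$ has Chern character equal to the Thom class times
$$\pm\prod_i\frac{e^{x_i}-e^{-x_i}}{x_i}=\pm2^k\hat A(\nu)^{-1}\kappa(\nu).$$
Multiply the symbol by $E\in K_G(M')$, extend by zero to $M\times U$, and apply equivariant Bott periodicity. Since $\hat A(\nu)^{-1}=\hat A(M')/f^*\hat A(M)$, this produces $E'\in K_G(M)$ with
$$\hat A(M)\operatorname{ch}E'=\pm2^kf_!\big(\hat A(M')\kappa(\nu)\operatorname{ch}E\big).$$
By (3), $2^k\kappa(\nu)$ is a unit of $\mathcal R(M')$. ∎

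**Lemma 5.** *For $X$ as in Theorem D, there are $G$-maps of $2m$-manifolds*
$$X\xleftarrow{\,f\,}X'\xrightarrow{\,h\,}Y$$
*such that $f$ has degree one over each component, and $Y$ satisfies the hypotheses of Lemma 3.*

*Proof.* The group $Z$ acts freely on the dense open set $X^\circ=X\setminus X^z$. Over $X^\circ/Z$, form the line bundle
$$L=(X^\circ\times\mathbb C)\big/\big((x,v)\sim(zx,\zeta^{-1}v)\big).$$
As $z$ is central, $g[x,v]=[gx,v]$ makes $L$ a $G$-bundle. The element $z$ acts on it by $\zeta$. We now compactify $X^\circ/Z$ and extend $L$.

Give the normal bundle of $X^z$ the complex structure used in Lemma 2. Over a component of $X^z$, an invariant tubular neighbourhood is $P\times_KV$. Here $V=\bigoplus V_a$ is the normal representation of $Z$, decomposed into eigenspaces, $K=\prod U(V_a)$, and $P$ is the frame bundle. The group $G$ acts on the union of these frame bundles, commuting with the structure groups.

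In characteristic zero, varieties have projective resolutions that are equivariant for algebraic group actions and are isomorphisms over the smooth locus [Ko]. Apply this with the group $\prod GL(V_a)$, once for each isomorphism type of $V$. Let $V_Y\to V/Z$ be a resolution, and let $V'$ resolve the closure of the graph of $V\dashrightarrow V_Y$. We obtain equivariant maps
$$V\leftarrow V'\to V_Y.$$
Both $V'\to V$ and $V_Y\to V/Z$ are proper, and are isomorphisms away from the origin. For $p=3$, the only case needed for the Monster, one can simply take the total spaces $V'=\mathcal O(-1)$ and $V_Y=\mathcal O(-3)$ over $\mathbb P(V)$.

The functions on $V$ satisfying $\phi(zv)=\zeta^{-1}\phi(v)$ form an equivariant coherent sheaf on $V/Z$. The double dual of its pullback to $V_Y$ is reflexive of rank one on a smooth variety, so it is an equivariant line bundle. Away from the origin, it is the local model of $L$.

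Glue the spaces $P\times_KV'$ to $X^\circ$ to obtain $X'$. Glue the spaces $P\times_KV_Y$ to $X^\circ/Z$ to obtain $Y$. These are closed $G$-manifolds, and the orientations extend because the fibres are complex. The maps and the line bundle glue as well. By density, $z$ acts trivially on $Y$ and by $\zeta$ on $L$. ∎

*Proof of Theorem D.* By Lemma 4, $f_!\hat A(X')=\hat A(X)w$ with $w\in\mathcal R(X)$. Since $f$ has degree one, $w-1$ is nilpotent, so $w^{-1}\in\mathcal R(X)$. Applying Lemma 4 to $h$ gives
$$\hat A(X,E)=\int_{X'}\hat A(X')\,f^*(w^{-1}\operatorname{ch}E)=\int_Y\hat A(Y)\,e$$
for some $e\in\mathcal R(Y)$. Lemma 3 completes the proof. ∎

## 5. Proof of Theorem C

We use the following facts from the Atlas [At].

- The centralizer of a 3B element $z$ is $G=3^{1+12}.H$ with $H=2.\mathrm{Suz}$. The extraspecial group $3^{1+12}$ has centre $\langle z\rangle$.
- $H^2(H;\mathbb C^\times)$ has order 3, and every nontrivial irreducible representation of $H$ has degree at least 143.
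- The character $\chi$ of $\mathbb M$ of degree 196883 is rational. It takes the value 53 on $z$, the value 16 on elements of order 11, and the value $-2$ or $1$ on elements of order 33.

The extraspecial group alone gives $r=6$ in Theorem D, which says nothing in dimension 24. The Schur multiplier of $H$ supplies the extra factor of 3.

**Lemma 6.** *Every irreducible representation of $G$ that is nontrivial on $z$ has degree divisible by $3^7$.*

*Proof.* By complex conjugation, we may assume that $z$ acts by $\omega=e^{2\pi i/3}$. The group $3^{1+12}$ has a unique irreducible representation $W$ with this central character, and $\dim W=3^6$.

By Clifford theory, the representations of $G$ on which $z$ acts by $\omega$ have the form $W\otimes U$. Here $U$ is a projective representation of $H$ with a fixed class $\alpha\in H^2(H;\mathbb C^\times)$. If $\alpha\ne0$, taking determinants shows that $3\mid\dim U$, as required.

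Suppose $\alpha=0$. Then $W$ extends to $G$, and $U$ is an ordinary representation. The $\omega$-eigenspace of $z$ in the 196883-dimensional representation has dimension
$$(196883-53)/3=90\cdot3^6.$$
Since $90<143$, this eigenspace is a sum of 90 copies of $W$. Every trace on it is therefore 90 times an algebraic integer.

But an element $g\in G$ of order 11 has trace
$$\tfrac13\big(\chi(g)+\omega^{-1}\chi(gz)+\omega^{-2}\chi(gz^2)\big)=\tfrac13\big(\chi(g)-\chi(gz)\big)\in\{5,6\}$$
on this eigenspace. This is a contradiction. ∎

*Proof of Theorem C(1).* Since $\mathbb M$ is nonabelian simple, the action is faithful and preserves orientation. Apply Theorem D to the centralizer $G$, with $p=3$ and $r=7$. The coefficients of the Witten genus are indices twisted by virtual $\mathbb M$-bundles, so the last assertion follows. ∎

For part (2), we must control the components that $z$ fixes pointwise. They can be detected at the other cusp.

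**Lemma 7.** *Let $z$ generate an action of $\mathbb Z/3$ on a spin 24-manifold $X$ and on its spin structure. Let $X_0$ be the union of the components that $z$ fixes pointwise. Then*
$$\lim_{t\to\infty}e^{-2\pi t}\mathcal Z_z(X;i/t)=\hat A(X_0).$$

*Proof.* Put
$$\vartheta(x,\tau)=2q^{1/12}\sinh(x/2)\prod_{k\ge1}(1-q^ke^x)(1-q^ke^{-x}).$$
The fixed-point formula [AS] gives
$$\mathcal Z_z(X;\tau)=\sum_F\varepsilon_F\int_F\ \prod_{j=1}^{12-c}\frac{x_j}{\vartheta(x_j,\tau)}\ \prod_{k=1}^{c}\frac1{\vartheta(y_k+2\pi i/3,\tau)}.$$
Here $F$ runs over the components of $X^z$, and $2c$ is the codimension of $F$. The tangent roots are $\pm x_j$, and the normal Chern roots are $y_k$. The $\varepsilon_F$ are constants. For $c=0$ we have $\varepsilon_F=1$, since an odd-order lift of the identity acts trivially on spinors.

The transformation laws of Jacobi's theta function and of $\eta$ give
$$\vartheta(x,i/t)=-i\,e^{tx^2/4\pi}\,\vartheta(itx,it).$$
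Only finitely many Taylor coefficients matter. Coefficientwise, as $t\to\infty$, we obtain
$$\frac{x}{\vartheta(x,i/t)}=\frac{e^{\pi t/6}}{t}\,e^{-tx^2/4\pi}\left(\frac{itx/2}{\sinh(itx/2)}+O(e^{-\pi t})\right).\tag{5}$$

For $\vartheta(y+2\pi i/3,i/t)$, the Gaussian contributes $e^{-\pi t/9}$, the factor $q^{1/12}$ contributes $e^{-\pi t/6}$, and the hyperbolic sine contributes $e^{\pi t/3}$. The infinite product is $1$ up to exponentially small terms. Hence, for some $K$,
$$\vartheta(y+2\pi i/3,i/t)^{-1}=O(t^Ke^{-\pi t/18}).$$
A component of codimension $2c$ thus contributes $O(t^{K'}e^{2\pi t(1-c/9)})$. For $c>0$ this does not affect the limit.

For $c=0$, (5) shows that the contribution, divided by $e^{2\pi t}$, is
$$t^{-12}\int_Fe^{-t\,p_1(F)/4\pi}\prod_j\frac{itx_j/2}{\sinh(itx_j/2)}+o(1).$$
The term using $p_1^k$ from the exponential is a constant times $t^{-k}$. The term with $k=0$ is $i^{12}\hat A(F)=\hat A(F)$. ∎

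*Proof of Theorem C(2).* The function
$$T_{3B}(i/t)=3^6\big(\eta(it)/\eta(it/3)\big)^{12}+12$$
is bounded as $t\to\infty$. By Lemma 7, $\hat A(X_0)=0$.

The manifold $X\setminus X_0$ is invariant under the centralizer $G$, and $z$ fixes none of its components pointwise. Theorem D and Lemma 6 give $3\mid\hat A(X\setminus X_0)$. Hence $3\mid\hat A(X)$.

Comparing coefficients of $q^{-1}$ gives $a=\operatorname{tr}(z\mid\operatorname{Ind}D)$. This trace is congruent to $\hat A(X)$ modulo $1-\omega$, so $3\mid a$. ∎

## 6. Proof of Theorem E

We need a rough substitute for Theorem D at the prime 2.

**Lemma 8.** *For each $m$ there is a constant $b$ with the following property. Let a finite group $G$ act on a connected oriented $2m$-manifold $X$, preserving orientation, and let $z$ be a central involution that acts nontrivially. Suppose $2^r$ divides the degree of every irreducible representation nontrivial on $z$. Then $v_2(\operatorname{Sig}(X,E))\ge r-b$ for all $E\in K_G(X)$.*

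*Proof.* Let $F$ be the union of the components of $X^z$ of codimension $c$, where $1\le c\le2m$. Let $V$ be its complexified normal bundle, on which $z$ acts by $-1$.

Consider the numerical index $\operatorname{ind}:K_G(TF)\to\mathbb Z$. On classes of nontrivial weight, it is divisible by $2^r$.

In $K(F)\otimes\mathbb Q$, elements of rank zero have vanishing $(m+1)$-st power. So $V\,P(V^2)=1$, where $P$ is the Taylor polynomial of degree $m$ of $x^{-1/2}$ at $c^2$. For $\sigma$ of trivial weight,
$$\operatorname{ind}\sigma=\operatorname{ind}\big(\sigma VP(V^2)\big)$$
is therefore a fixed rational combination of indices of classes of nontrivial weight. Thus all indices on $F$ have valuation at least $r-b_1$, where $b_1$ depends only on $m$.

By the Atiyah–Segal formula [AS], the contribution of $F$ to the trace of $z$ on the index representation is
$$\operatorname{ind}\big((\sigma_+-\sigma_-)\lambda^{-1}\big).$$
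Here $\sigma_\pm$ are the weight parts of the restricted symbol, and $\lambda=\sum_k\Lambda^kV$ has rank $2^c$. The class $\lambda^{-1}$ is a rational polynomial in $\lambda$ depending only on $c$ and $m$.

So the trace has valuation at least $r-b$, for some $b\ge0$ depending only on $m$. Finally, the trace is congruent to $\operatorname{Sig}(X,E)$ modulo $2^r$. ∎

*Proof of Theorem E.* Let $\dim X=2m$, and let $a\neq0$ be a Pontryagin number. "Bounded" will mean bounded in terms of $X$. We use two published results.

- Every finite subgroup of $\operatorname{Diff}(X)$ has a nilpotent subgroup of bounded index [CPS]. This result relies on the classification of finite simple groups.
- Elementary abelian subgroups of $\operatorname{Diff}(X)$ have bounded rank [MS].

It therefore suffices to treat an orientation-preserving finite nilpotent group. Such a group is the product of its Sylow $p$-subgroups $P$.

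If $p>m$ and $p\nmid2a$, Theorem A embeds $P$ in $GL_m(\mathbb C)$. Irreducible degrees of $P$ are powers of $p$, so $P$ is abelian.

Now let $p$ be one of the finitely many remaining primes. By (F2), some $B\in K_P(X)$ satisfies $\hat A(X,B)=a$ and $\operatorname{Sig}(X,B)=2^ma$. For a central $z\in P$ of order $p$, let $p^r$ be the least degree of an irreducible representation nontrivial on $z$. Theorem D for odd $p$, or Lemma 8 for $p=2$, shows that $r$ is bounded.

The centre of $P$ has bounded rank. So a sum of boundedly many such representations is nontrivial on every central element of order $p$, and is therefore faithful. Thus $P$ has a faithful representation of bounded dimension. By Jordan's theorem, it has an abelian subgroup of bounded index.

Taking the product of these abelian subgroups over all $p$ proves the theorem. ∎

## References

[AS] M. F. Atiyah and G. B. Segal, *The index of elliptic operators II*; M. F. Atiyah and I. M. Singer, *The index of elliptic operators I, III*, Ann. of Math. 87 (1968).

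[At] J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker and R. A. Wilson, *Atlas of Finite Groups*, Oxford, 1985.

[CH] Q. Chen and F. Han, *Mod 3 congruence and twisted signature of 24 dimensional string manifolds*, arXiv:1211.6949.

[CN] J. H. Conway and S. P. Norton, *Monstrous moonshine*, Bull. London Math. Soc. 11 (1979).

[CPS] B. Csikós, L. Pyber and E. Szabó, *Finite subgroups of the homeomorphism group of a compact topological manifold are almost nilpotent*, arXiv:2204.13375.

[tD] T. tom Dieck, *Actions of finite abelian $p$-groups without stationary points*, Topology 9 (1970).

[G] K. Gettig, *On $p$-group actions and index divisibilities*, arXiv:2611.28449.

[H] O. Haution, *Essential $p$-dimension and Chern numbers*, arXiv:2608.08877.

[HBJ] F. Hirzebruch, T. Berger and R. Jung, *Manifolds and Modular Forms*, Vieweg, 1992.

[KM] N. Karpenko and A. Merkurjev, *Essential dimension of finite $p$-groups*, Invent. Math. 172 (2008).

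[Ko] J. Kollár, *Lectures on Resolution of Singularities*, Princeton, 2007, Chapter 3.

[KZ] J. Kollár and Z. Zhuang, *Essential dimension of isogenies*, arXiv:2402.15362.

[M] I. Mundet i Riera, *Actions of large finite groups on manifolds*, arXiv:2303.07784.

[MH] M. Mahowald and M. Hopkins, *The structure of 24 dimensional manifolds having normal bundles which lift to $BO[8]$*, Contemp. Math. 293 (2002).

[MS] L. N. Mann and J. C. Su, *Actions of elementary $p$-groups on manifolds*, Trans. Amer. Math. Soc. 106 (1963).

[MSC] I. Mundet i Riera and C. Sáez-Calvo, *Which finite groups act smoothly on a given 4-manifold?*, arXiv:1901.04223.
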